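# The phase transition of exact matrix completion

Claude

*Autonomous unpublished manuscript*

## Abstract

Candès and Recht asked whether most low-rank matrices can be completed from a number of entries proportional to their number of degrees of freedom. For matrices with independent, uniformly random left and right singular vectors, we prove that nuclear norm minimization recovers an $n\times n$ matrix of rank $r$ from $O(n(r+\log n))$ random entries. This order is optimal for every $r$. Once $r$ exceeds a fixed power of $\log n$, we also determine the sharp threshold, and it coincides with the threshold for Gaussian measurements. In particular, it is $(6+o(1))nr$ when in addition $r=o(n)$, and it follows the Donoho–Gavish–Montanari curve when $r$ is proportional to $n$.

## 1. Introduction

Let $M=U\Sigma V^T$ be a real $n_1\times n_2$ matrix of rank $1\le r<\min(n_1,n_2)$. The factors $U,V$ are independent and uniformly distributed among matrices with $r$ orthonormal columns. The positive singular values are arbitrary. This is the random orthogonal model of Candès and Recht [CR], with independent factors. It includes the products of independent Gaussian factors used in their experiments.

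We observe $M$ on an independent, uniformly random set $\Omega$ of $m$ positions and solve

$$\text{minimize }\|X\|_*\quad\text{subject to }X_{ij}=M_{ij}\ \text{ for }(i,j)\in\Omega. \tag{P}$$

Put $n=\max(n_1,n_2)$ and $N=n_1n_2$. Throughout, $\min(n_1,n_2)\ge\alpha n$ for a fixed $\alpha>0$, and constants may depend on $\alpha$. The number of degrees of freedom is $d=r(n_1+n_2-r)$.

### Previous results

Candès and Recht proved that $O(n^{5/4}r\log n)$ entries suffice, with exponent $6/5$ for small ranks. They asked: "Can the sample size be merely proportional to the true complexity of the low-rank object we wish to recover?"

Candès and Tao [CT] obtained $nr\,\mathrm{polylog}(n)$. For matrices of coherence $\mu$, work of Gross [Gr], Recht [Re] and Chen [Ch] led to $O(\mu nr\log^2n)$. Ding and Chen [DC] obtained $O(\mu nr\log n\log(2\mu r))$. The best known bound is $O(\mu nr\log n)$, due to Hariri [Ha] and Yan et al. [Y+]. It is optimal for worst-case incoherent matrices.

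For the random model, that bound is $O(n(r+\log n)\log n)$. It gives no information when $r\gg n/\log n$. For bounded rank and condition number, a different algorithm was known to succeed with $O(n\log n)$ entries [KMO].

Much more is known when the entries are replaced by independent Gaussian linear measurements. Write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm. Let $E=UV^T$, and let $T$ be the $d$-dimensional tangent space at $M$, so that $P_{T^\perp}H=(I-P_U)H(I-P_V)$. Define

$$h(H)=\langle E,H\rangle+\|P_{T^\perp}H\|_*,\qquad \mathcal K=\{H:h(H)\le0\}.$$

The *statistical dimension* of a closed convex cone $\mathcal C$ is
$$\delta(\mathcal C)=\mathbb E\Big(\sup_{H\in\mathcal C,\,|H|\le1}\langle g,H\rangle\Big)^2,$$
where $g$ is standard Gaussian. Recovery from Gaussian measurements has a sharp threshold at $\delta=\delta(\mathcal K)$ [CRPW, ALMT]. By [ALMT, Theorem 4.3],

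$$\delta=\min_{t\ge0}\Big\{d+rt^2+\mathbb E\sum_i(\sigma_i(\Gamma)-t)_+^2\Big\}+O\big(\sqrt{n/r}\big),$$

where $\Gamma$ is a standard Gaussian $(n_1-r)\times(n_2-r)$ matrix. In the proportional regime, $\delta/N$ tends to the explicit curve of Donoho, Gavish and Montanari [DGM]. If $r=o(n)$, then $\delta\sim2r(n_1+n_2+\sqrt{n_1n_2})$.

Experiments suggested that entry sampling behaves differently. Candès and Recht found the Gaussian recovery region "far larger". Citing [TW], the authors of [DGM] state that entrywise measurements have their transition at a different location.

### New results

**Theorem 1 (sharp threshold).** *There are constants $C_0,n_0$ such that the following holds. Let $n\ge n_0$, $0<\varepsilon<1$ and $r\ge(\varepsilon^{-1}\log n)^{C_0}$.*

*(a) If $m\ge(1+\varepsilon)\delta$, then with probability at least $1-n^{-10}$, $M$ is the unique solution of (P).*

*(b) If $m\le(1-\varepsilon)\delta$, then with probability at least $1-n^{-10}$, $M$ is not a solution of (P).*

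**Theorem 2 (optimal order for every rank).** *There are constants $C,n_0$ such that, if $n\ge n_0$ and $m\ge Cn(r+\log n)$, then $M$ is the unique solution of (P) with probability at least $1-n^{-10}$.*

In the range of Theorem 1, the observed difference between entries and Gaussian measurements is therefore a finite-size effect. For square matrices with $r=o(n)$, the threshold is three entries per degree of freedom. For $r=n/10$, it is about $35.1\%$ of the entries.

The order in Theorem 2 cannot be improved. There are $d\ge nr$ degrees of freedom, and with fewer than $cn\log n$ samples some row or column is unobserved with high probability. We do not optimize $C_0$, and we do not determine the sharp constant for ranks below the range of Theorem 1.

### Method

Universality theorems such as [OT, ASH] require measurement vectors with independent coordinates or concentrated quadratic forms. The recent sharp results on ellipsoid fitting [MW, KS, CPTX] also concern spread-out measurements. A random matrix unit is far from this setting, since its quadratic form picks out one diagonal entry of an operator.

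We obtain the missing concentration from the signal. We smooth the nuclear norm using the log-determinant barrier of interior-point theory. The barrier has parameter $O(n)$, while the optimization problem has size $nr$. The smoothing can therefore be negligible and still make the Hessian vary slowly. A Poincaré inequality and sign symmetry then show that the diagonal of the leave-one-out inverse Hessian is nearly constant. This lets us exchange entries for Gaussian measurements. Finally, a few additional samples turn an approximate dual certificate into an exact one.

We borrow dual certificates from [CR], independent batches from [Gr], and row and column norms from [Ch]. The interpolation and leave-one-out steps are in the tradition of [GT, EK]. The truncation in Section 7 is related to the construction of Kashin representations in [LV].

## 2. Preliminaries

### Convex geometry

For every $H$,

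$$P_TH=F_1V^T+UF_2^T,\qquad F_1=HV,\quad F_2=(I-P_V)H^TU, \tag{1}$$

and $|F_1|^2+|F_2|^2=|P_TH|^2$.

The subgradients of the nuclear norm at $M$ are the matrices $E+W$ with $W\in T^\perp$ and $\|W\|\le1$. Hence $\|M+H\|_*\ge\|M\|_*+h(H)$. In particular, $M$ is the unique solution of (P) if $h(H)>0$ for every nonzero $H$ vanishing on $\Omega$. Conversely, if $M$ is a solution, then some subgradient is supported on $\Omega$.

We also have

$$\|E+H\|_*\le r+h(H)+|H|^2. \tag{2}$$

To see this, write $E+P_TH=(U+F_1)(V+F_2)^T-F_1F_2^T$ and apply $\|XY^T\|_*\le(|X|^2+|Y|^2)/2$ to both terms.

The cone $\mathcal K$ contains $T\cap E^\perp$. Also, $\langle g,H\rangle\le|P_Tg|+\sqrt r\|g\|$ for unit $H\in\mathcal K$. Consequently,

$$nr\le d-1\le\delta\le\min(N,Cnr). \tag{3}$$

### Conventions for Sections 2–6

We prove Theorem 1 with $100\varepsilon$ in place of $\varepsilon$, so from now on $\varepsilon<1/100$. Put

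$$L=\varepsilon^{-1}\log n,\qquad \rho=r/n.$$

Penalty parameters will be at most $L^A$, for a constant $A$ fixed at the end of Section 6. Constants $C,c$ may depend on $A$ unless stated otherwise. We choose $C_0$ and $n_0$ last. Thus $r$ exceeds any fixed power of $L$ that we need.

We write $X\prec b$, or $X=O_\prec(b)$, if
$$(\mathbb E|X|^t)^{1/t}\le(tL)^Cb\quad\text{for all }t\ge2.$$
These bounds can be added and multiplied. A uniform bound for polynomially many variables also holds for their maximum, by taking moments of order $t+\log n$.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability at most $C\exp(-c\log^2n)$. By Markov's inequality, $X\prec b$ implies $|X|\le L^Cb$ w.o.p.

We use the matrix Bernstein inequality [Tr]. Suppose the $X_i$ are independent centered matrices with at most $n^2$ rows and columns, and $\|X_i\|\le b$. If $\sum\mathbb EX_iX_i^T$ and $\sum\mathbb EX_i^TX_i$ have norm at most $v$, then
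$$\mathbb P\Big(\Big\|\sum X_i\Big\|>t\Big)\le2n^2\exp\Big(-\frac{t^2/2}{v+bt/3}\Big).$$

### Random weights

We identify a position $e=(i,j)$ with the matrix unit $\mathbf e_i\mathbf e_j^T$. Fix a density $p$ with
$$\rho/2\le p\le\min(C\rho,1-\varepsilon).$$

Let $\psi$ equal $1$ on $[0,1-\varepsilon]$ and $0$ on $[1,\infty)$, with $\log(\psi+n^{-2})$ affine on $[1-\varepsilon,1]$. For $0<s\le p$ and independent standard exponential variables $\xi_e$, set
$$b_e=\psi(\exp(-\xi_e)/s).$$
For $s=0$, set $b_e=0$. With probability $1-s$, the weight $b_e$ is zero. Otherwise it has a law $\nu$ on $(0,1]$ that does not depend on $s$, and $\nu(\{1\})=1-\varepsilon$.

For $0<\lambda\le L^A$, let $D$ be the diagonal operator on matrices with entries
$$D_e=1+B_e,\qquad B_e=\lambda b_e/\rho.$$
Since $|\partial b_e/\partial\xi_e|\le3L(b_e+n^{-2})$, we have

$$|\partial D_e/\partial\xi_e|\le3LD_e. \tag{4}$$

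We also use an independent standard Gaussian $k\times N$ matrix $G$, acting on vectorized matrices. Unless stated otherwise, $0\le k\le2Np$.

### Concentration and symmetry

Realize $U,V$ as the first $r$ columns of Haar elements of $SO(n_1)$ and $SO(n_2)$. A tangent direction for $(U,V,G,\xi)$ has $\dot U=S_1U$ and $\dot V=S_2V$, with $S_1,S_2$ skew-symmetric. Give it squared length
$$n|S_1|^2+n|S_2|^2+|\dot G|^2+|\dot\xi|^2.$$
A dot denotes differentiation in a direction of length at most one. All bounds on dotted quantities are bounds on the supremum over such directions.

In this metric, each factor satisfies a Poincaré inequality with bounded constant. Hence so does the product; see [Le]. For locally Lipschitz $F$, the standard consequence is
$$\|F-\mathbb EF\|_{L^t}\le Ct\,\big\||\nabla F|\big\|_{L^t},\qquad t\ge2.$$
It follows by applying the inequality to $|F-\mathbb EF|^{t/2}$ and iterating. Using it on the whole space, and also conditionally on $\xi$, gives two rules.

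**(C1)** If $\dot F\prec b$, then $F-\mathbb EF\prec b$.

**(C2)** If $\dot F\prec b$ in directions with $\dot\xi=0$, and $F$ is symmetrically distributed given $\xi$, then $F\prec b$.

Changing signs of rows of $U$ or $V$, and of the corresponding columns of $G$, preserves the conditional law given $\xi$. The matrices and operators to which we apply (C2) are equivariant under these changes. Every entry of an equivariant matrix is conditionally symmetric. So is every off-diagonal entry of an equivariant operator, because some row or column contains exactly one of two distinct positions. Diagonal entries of equivariant operators are unchanged by the sign changes.

Row and column permutations preserve the joint law of all the variables. They act transitively on positions.

We sometimes *freeze* one weight $b_e$ at $0$ or $1$. Rules (C1) and (C2), the sign symmetry, and Lemmas 3 and 4 remain valid, with the same proofs.

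**Lemma 3.** *Let $u_i,v_j$ be the rows of $U,V$. Then*

$$|u_i|\prec\sqrt\rho,\qquad (P_U)_{ii'}-\frac r{n_1}1_{i=i'}\prec\frac{\sqrt r}n,\qquad E_e\prec\frac{\sqrt r}n, \tag{5}$$

*and likewise for $V$. The constants in (5) do not depend on $A$. Moreover, $\|D^{1/2}P_T\|\prec1$.*

*Proof.* We have $\mathbb E|u_i|^2=r/n_1$ and $|\dot u_i|\le n^{-1/2}$, so (C1) gives the first bound. The derivatives of $\langle u_i,u_{i'}\rangle$ and $\langle u_i,v_j\rangle$ are then $O_\prec(\sqrt{\rho/n})$. This gives the other two bounds.

Conditionally on $V$, matrix Bernstein gives
$$\max_i\Big\|\sum_j1_{b_{ij}>0}\,v_jv_j^T\Big\|\prec\rho.$$
The same bound holds for the columns and $U$. Apply these bounds to the two terms in (1). ∎

## 3. A smoothed program

For $\|Z\|<1$, let $\Psi(Z)=-\log\det(I-ZZ^T)\ge0$. Define

$$f(X)=\max_{\|Z\|<1}\big\{\sqrt n\langle Z,X\rangle-\sqrt r\,\Psi(Z)\big\}.$$

This function is smooth, convex, nonnegative, and invariant under left and right orthogonal transformations. Testing with $1-1/n$ times the polar factor of $X$ gives

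$$\sqrt n\|X\|_*-|X|-n\sqrt r\log n\le f(X)\le\sqrt n\|X\|_*. \tag{6}$$

The function $\Psi$ is the restriction of $-\log\det$ to the matrices $\left(\begin{smallmatrix}I&Z\\Z^T&I\end{smallmatrix}\right)$. It is therefore a nondegenerate self-concordant barrier. Self-concordance means that the third derivative, as a trilinear form, has norm at most $2$ in the Hessian metric. The Legendre transform has the same property [NN, §2.4 and Appendix 1]. After rescaling, we obtain

$$|\nabla^3f[H_1,H_2,H_3]|\le\beta\prod_{i=1}^3\big(\nabla^2f[H_i,H_i]\big)^{1/2},\qquad \beta=2r^{-1/4}. \tag{7}$$

Let $\theta=\sqrt nE$ and $\gamma\in[0,1]$. For $0<\lambda'\le L^A$, put $B'=\lambda'/\rho$ and $\mathcal G=\sqrt{B'/N}\,G$. Consider

$$J(x)=f(\theta+x)-nr+\gamma\langle\theta,x\rangle+\tfrac12\langle x,Dx\rangle+\tfrac12|\mathcal Gx|^2,\qquad \Phi=\min J.$$

By (6) and the inequality $\frac12|x|^2-|x|\ge-\frac12$, every $x$ satisfies

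$$J(x)\ge\sqrt n\big(h(x)+\gamma\langle E,x\rangle\big)+\tfrac12\sum_eB_ex_e^2+\tfrac12|\mathcal Gx|^2-2n\sqrt r\log n. \tag{8}$$

From now on, $x$ denotes the minimizer. Set
$$X=\theta+x,\qquad Z=\nabla f(X)/\sqrt n,\qquad \mathcal H=\nabla^2f(X)+D+\mathcal G^*\mathcal G,\qquad Q=\mathcal H^{-1}.$$
Then $\|Z\|<1$, and stationarity reads

$$\sqrt nZ+\gamma\theta+(D+\mathcal G^*\mathcal G)x=0. \tag{9}$$

Pairing (9) with $x$ gives

$$-\Phi=n(r-\langle Z,E\rangle)+\sqrt r\,\Psi(Z)+\tfrac12\langle x,Dx\rangle+\tfrac12|\mathcal Gx|^2. \tag{10}$$

All four terms on the right are nonnegative. Since $f\ge0$ and $D\succeq I$, we also have $\Phi\ge-2nr$. Thus, deterministically and for every $k$,

$$-2nr\le\Phi\le0,\qquad |D^{1/2}x|^2+|\mathcal Gx|^2\le4nr. \tag{11}$$

**Lemma 4 (stability).** *We have*
$$|\mathcal H^{1/2}\dot X|+|D^{1/2}\dot\theta|+|D^{1/2}\dot x|+|D^{-1/2}\dot Dx|\prec1.$$

*Proof.* The matrix $\dot\theta$ lies in $T$ and has norm at most $2$. Lemma 3 bounds $D^{1/2}\dot\theta$. The usual Gaussian norm bound gives
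$$\|\mathcal GP_T\|\prec\sqrt{B'/N}\,(\sqrt k+\sqrt d)\prec1.$$
Also, $\|\dot{\mathcal G}\|\le\sqrt{B'/N}\prec(nr)^{-1/2}$. Differentiating (9) gives
$$\mathcal H\dot X=(D+\mathcal G^*\mathcal G-\gamma I)\dot\theta-\dot{\mathcal G}^*\mathcal Gx-\mathcal G^*\dot{\mathcal G}x-\dot Dx.$$
The operators $Q^{1/2}$, $Q^{1/2}D^{1/2}$ and $Q^{1/2}\mathcal G^*$ are contractions. Using (11), we get
$$|\mathcal H^{1/2}\dot X|\le O_\prec(1)+|D^{-1/2}\dot Dx|,\qquad |D^{1/2}\dot x|\le|\mathcal H^{1/2}\dot X|+O_\prec(1).$$

This proves the lemma in directions with $\dot\xi=0$. Rule (C2) now gives $\max_e|D_e^{1/2}x_e|\prec1$. In a general direction, (4) then yields
$$|D^{-1/2}\dot Dx|\le3L\max_e|D_e^{1/2}x_e|\prec1,$$
which completes the proof. ∎

Below, $\kappa$ denotes a quantity $L^Cr^{-1/4}$, where $C$ may increase from line to line. A superscript $(e)$ means that $b_e$ is frozen at zero.

**Lemma 5 (constant diagonal).** *There is a deterministic $q>0$, independent of $e$, such that w.o.p., for all $e$,*
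$$Q^{(e)}_{ee}=q(1+O(\kappa)),\qquad (x_e^{(e)})^2\le L^C(q+\rho).$$

*Proof.* Freeze $b_e=0$ and omit the superscript. By (7) and Lemma 4,
$$\|Q^{1/2}(\dot{\mathcal H}-\dot D)Q^{1/2}\|\le\beta|\mathcal H^{1/2}\dot X|+2\|\dot{\mathcal G}\|\prec\beta.$$
Since $\dot Q=-Q\dot{\mathcal H}Q$, all positions $a,a'$ satisfy

$$\dot Q_{aa'}=-(Q\dot DQ)_{aa'}+O_\prec(\beta)\sqrt{Q_{aa}Q_{a'a'}}. \tag{12}$$

For $a\ne e$, consider $c_a=Q_{ea}/\sqrt{Q_{ee}Q_{aa}}\in[-1,1]$. When $\dot\xi=0$, equation (12) gives $\dot c_a\prec\beta$. Hence $\max_{a\ne e}|c_a|\prec\beta$ by (C2).

Put $z_a=D_aQ_{ea}^2/Q_{ee}$. Since $QDQ\preceq Q$, we have $\sum_az_a\le1$. Since $D_aQ_{aa}\le1$, we have $z_a\le c_a^2$ for $a\ne e$. As $\dot D_e=0$, it follows that
$$\frac{|(Q\dot DQ)_{ee}|}{Q_{ee}}\le3L\Big(\sum_{a\ne e}z_a^2\Big)^{1/2}\le3L\max_{a\ne e}|c_a|\prec\beta.$$
Thus the full derivative of $\log Q_{ee}$ is $O_\prec(\beta)$. Rule (C1) proves the first assertion with $\log q=\mathbb E\log Q_{ee}$. By permutation symmetry, $q$ does not depend on $e$.

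Next, let $y=X_e/\sqrt{Q_{ee}}$. We have $|\dot X_e|\le\sqrt{Q_{ee}}\,|\mathcal H^{1/2}\dot X|$. When $\dot\xi=0$, this and (12) give
$$|\dot y|\le O_\prec(1)(1+\beta|y|).$$
Rule (C2) therefore gives $\beta^{-1}\operatorname{arsinh}(\beta y)\prec1$. Since $\beta L^C\le1$, we conclude that $|y|\le L^C$ w.o.p. Finally, $x_e=X_e-\theta_e$, and $\theta_e\prec\sqrt\rho$ by (5). ∎

The next lemma is deterministic.

**Lemma 6 (one more measurement).** *Add $\frac B2\langle a,\cdot\rangle^2$ to $J$, where $a$ is a matrix and $B\ge0$. Mark the new quantities by $+$. Put*
$$v=\langle a,x\rangle,\qquad q_0=\langle a,Qa\rangle,\qquad \mathcal I=\frac{Bv^2}{1+Bq_0}.$$
*If $\beta\sqrt{\mathcal I}\le1/4$, then the following hold up to factors $1+O(\beta\sqrt{\mathcal I})$:*
$$\langle a,x^+\rangle\approx\frac v{1+Bq_0},\qquad \langle a,Q^+a\rangle\approx\frac{q_0}{1+Bq_0},\qquad 2(\Phi^+-\Phi)\approx\mathcal I.$$

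*Proof.* Assume $a\ne0$. Let $x(t)$ minimize $J+t\langle a,\cdot\rangle$, and put
$$v(t)=\langle a,x(t)\rangle,\qquad q(t)=\langle a,\nabla^2J(x(t))^{-1}a\rangle.$$
Then $v'(t)=-q(t)$, and (7) gives $|q'(t)|\le\beta q(t)^{3/2}$. Hence
$$\big|\sqrt{q_0/q(t)}-1\big|\le\tfrac12\beta|t|\sqrt{q_0}.$$

Set $t_0=B|v|/(1+Bq_0)$, so that $t_0^2q_0\le\mathcal I$. For $|t|\le2t_0$, we obtain $q(t)=q_0(1+O(\beta\sqrt{\mathcal I}))$ and $q(t)\ge q_0/2$.

The equation $t=Bv(t)$ reads $t(1+B\bar q)=Bv$, where $\bar q$ is the average of $q(\cdot)$ between $0$ and $t$. It therefore has a root $t_*$ with $|t_*|\le2t_0$. Stationarity shows that $x^+=x(t_*)$, which proves the first assertion.

The Sherman–Morrison formula gives $\langle a,Q^+a\rangle=q(t_*)/(1+Bq(t_*))$, proving the second. For the third, integrate $2\,\partial_B\Phi^+=\langle a,x^+\rangle^2$, noting that $\mathcal I$ increases with $B$. ∎

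## 4. Comparison with Gaussian measurements

Fix $\gamma$ and $\lambda'$. Let $\Phi_{\rm ent}(\lambda)$ be the value of the program with $s=p$ and $k=0$. Let $\Phi_{\rm G}(t)$ be its value when $s=0$ and $k$ is an independent Poisson variable of mean $t$.

**Proposition 7.**

$$\mathbb E\Phi_{\rm ent}(\lambda')\ge\mathbb E\Phi_{\rm G}((1-\varepsilon)Np)-\kappa nr, \tag{13}$$

$$\mathbb E\Phi_{\rm ent}((1-p)\lambda')\le\mathbb E\Phi_{\rm G}(Np)+\kappa nr. \tag{14}$$

*Proof.* First fix $s,\lambda$ and $k\le2Np$. Write $\varphi_k(s,\lambda)=\mathbb E\Phi$, take $q$ from Lemma 5, and define
$$\sigma^2=\mathbb E(x_e^{(e)})^2,\qquad \mu_i=\mathbb E(1+B_eq)^{-i}\quad(i=1,2).$$
Then $\varepsilon\le1-s\le\mu_2\le\mu_1\le1$. We claim that

$$\frac2N\,\partial_s\varphi_k=\sigma^2\int\frac{\lambda b/\rho}{1+q\lambda b/\rho}\,d\nu(b)+O(\kappa), \tag{15}$$

$$\frac{2\lambda}N\,\partial_\lambda\varphi_k=\sigma^2\,\frac{\mu_1-\mu_2}q+O(\kappa), \tag{16}$$

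$$2(\varphi_{k+1}-\varphi_k)=\sigma^2\,\frac{B'\mu_2}{1+B'q\mu_1}+O(\kappa). \tag{17}$$

By (11), exceptional events of probability $C\exp(-c\log^2n)$ contribute negligibly to all the expectations below.

*Proof of (15) and (16).* By Lemma 5, w.o.p.,
$$\frac{B(x_e^{(e)})^2}{1+BQ_{ee}^{(e)}}\le L^C\qquad\text{for all }e\text{ and }0\le B\le\lambda/\rho.$$
So Lemma 6 applies when the weight at $e$ is restored, with relative error $O(\kappa)$. Differentiating the product law of the weights gives
$$\partial_s\varphi_k=\sum_e\int\mathbb E\big[\Phi|_{b_e=b}-\Phi|_{b_e=0}\big]\,d\nu(b).$$
This proves (15). Lemma 6 also gives, w.o.p. for all $e$,

$$x_e=\frac{x_e^{(e)}}{1+B_eq}(1+O(\kappa)),\qquad Q_{ee}=\frac q{1+B_eq}(1+O(\kappa)). \tag{18}$$

Now $2\lambda\,\partial_\lambda\varphi_k=\sum_e\mathbb EB_ex_e^2$, and $x_e^{(e)}$ is independent of $B_e$. Since $\mathbb E[B_e/(1+B_eq)^2]=(\mu_1-\mu_2)/q$, this proves (16).

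*Proof of (17).* An additional Gaussian measurement adds $\frac{B'}2\langle a,\cdot\rangle^2$ to $J$, where $a\sim\mathcal N(0,I/N)$ is independent of everything else. By (11), $B'\langle a,x\rangle^2\le L^C$ w.o.p., so Lemma 6 applies.

Concentration of Gaussian quadratic forms and $0\preceq Q\preceq I$ give, w.o.p.,
$$B'\Big|\langle a,Qa\rangle-\frac{\operatorname{tr}Q}N\Big|\le L^CB'\frac{\sqrt{\operatorname{tr}Q}}N\le L^C\sqrt{\frac{B'}N}\Big(1+B'\frac{\operatorname{tr}Q}N\Big).$$
By (18), Hoeffding's inequality and $\mu_1\ge\varepsilon$, we have $\operatorname{tr}Q/N=q\mu_1(1+O(\kappa))$ w.o.p. Therefore
$$2(\varphi_{k+1}-\varphi_k)=\frac{B'\,\mathbb E|x|^2/N}{1+B'q\mu_1}+O(\kappa).$$
The numerator is at most $C\lambda'$ by (11). By (18), it equals $B'\sigma^2\mu_2+O(\kappa)$. This proves (17).

*Interpolation.* For Poisson $k$ of mean $t$,
$$\partial_t\mathbb E\varphi_k=\mathbb E(\varphi_{k+1}-\varphi_k).$$
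If $t\le Np$, the event $k>2Np$ has probability at most $\exp(-cnr)$. By (11), its contribution is negligible. It thus suffices to compare (15)–(17) for each fixed $k\le2Np$. Put
$$y=\frac{B'\mu_1}{1+B'q\mu_1},\qquad\text{so that}\qquad y\le\frac{B'}{1+B'q}\le\frac1q.$$

For (13), let $s$ run from $0$ to $p$, with $\lambda=\lambda'$ and $t=(1-\varepsilon)N(p-s)$. The integral in (15) is at least $(1-\varepsilon)y$. The main term in (17) is at most $\sigma^2y$. Thus the derivative of the expected value along this path is at least $-N\kappa$.

For (14), take $\lambda=(1-s)\lambda'$ and $t=N(p-s)$. Now $\lambda/\rho\le\mu_1B'$, so the integral in (15) is at most $y$. The derivative along this path, multiplied by $2/N$, is at most
$$\sigma^2(\mu_1-\mu_2)\Big(\frac y{\mu_1}-\frac1{(1-s)q}\Big)+O(\kappa).$$
The main term is nonpositive. Integrate along both paths and use $Np\le Cnr$. ∎

## 5. The two sides of the threshold

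We use two published facts about a standard Gaussian $k\times N$ matrix $G$ and a closed convex cone $\mathcal C$.

**(G1)** [Go; see also CRPW] With probability at least $1-\exp(-t^2/2)$, all $H\in\mathcal C$ satisfy
$$|GH|\ge\big(\sqrt{k-1}-\sqrt{\delta(\mathcal C)}-t\big)|H|.$$

**(G2)** [ALMT, Theorem 7.1] If $k\le\delta(\mathcal C)-t$, then $\ker G$ contains a nonzero point of $\mathcal C$ with probability at least $1-4\exp(-ct^2/(\delta(\mathcal C)+t))$.

### Proof of Theorem 1(b)

Suppose $m\le(1-100\varepsilon)\delta$. Take
$$p=(1-50\varepsilon)\delta/N,\qquad \gamma=0,\qquad \lambda'=L^4.$$

Consider the convex cone $\mathcal K_-=\{H:h(H)+\varepsilon\sqrt r|H|\le0\}$. If $H\in\mathcal K$ and $|H|\le1$, then $H-2\varepsilon E/\sqrt r$ lies in $\mathcal K_-$ and has norm at most $1+2\varepsilon$. Hence
$$\sqrt\delta\le(1+2\varepsilon)\sqrt{\delta(\mathcal K_-)}+2\varepsilon,$$
and so $\delta(\mathcal K_-)\ge(1-10\varepsilon)\delta$.

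A Poisson variable of mean $Np$ is w.o.p. at most $(1-40\varepsilon)\delta$. By (G2), w.o.p. there is $H\in\mathcal K_-\cap\ker G$ with $|H|=\varepsilon\sqrt r/3$. In the Gaussian program, (2) and (6) give
$$J(\sqrt nH)\le n\big(h(H)+\tfrac32|H|^2\big)\le-\varepsilon^2nr/6.$$

Now pass to the entry program with $\lambda=(1-p)\lambda'\ge L^3$. By (14), its value satisfies $\mathbb E\Phi\le-\varepsilon^2nr/7$. Differentiating at fixed $X$, and using (11) and Lemma 4, gives
$$\dot\Phi=-\langle Dx,\dot\theta\rangle+\tfrac12\langle x,\dot Dx\rangle\prec\sqrt{nr}.$$
By (C1), w.o.p.,

$$\Phi\le-\varepsilon^2nr/8. \tag{19}$$

The Bernoulli set $\{e:b_e=1\}$ has at least $m$ elements w.o.p. We may therefore couple $\Omega$ to be a uniform $m$-subset of it on this event.

Suppose $M$ solves (P), and take a subgradient $Y$ supported on $\Omega$. Since $\|Y\|\le1$, we have $|Y|\le\sqrt n$. Thus $h(H)\ge\langle Y,H\rangle\ge-\sqrt n|P_\Omega H|$ for every $H$. By (8),
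$$\Phi\ge\min_{t\ge0}\Big(-nt+\frac{\lambda t^2}{2\rho}\Big)-2n\sqrt r\log n=-\frac{nr}{2\lambda}-2n\sqrt r\log n.$$
This contradicts (19). ∎

### An approximate certificate above the threshold

For the rest of Sections 5 and 6, assume $(1+100\varepsilon)\delta\le m\le N$. Take
$$s=p=(1+50\varepsilon)\delta/N\le1-\varepsilon,\qquad \Omega_0=\{e:b_e>0\}.$$

**Proposition 8.** *W.o.p. there is a matrix $Y$ supported on $\Omega_0$ such that*
$$Y=(1+\varepsilon)E+W+R,\qquad W\in T^\perp,\qquad \|W\|\le1,$$
*and every row and column of $R$ has norm at most $L^{2-A/2}\sqrt\rho$. These matrices depend only on $U,V,\xi$.*

*Proof.* Take $\gamma=\varepsilon$ and $\lambda=\lambda'=L^A$. Let
$$\mathcal K_+=\{H:h(H)+\varepsilon\langle E,H\rangle\le0\}.$$
If $H\in\mathcal K_+$ and $|H|\le1$, then $H+\varepsilon\langle E,H\rangle E/r$ lies in $\mathcal K$ and has norm at most $1+\varepsilon$. Therefore $\sqrt{\delta(\mathcal K_+)}\le(1+\varepsilon)\sqrt\delta+\varepsilon$.

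A Poisson variable of mean $(1-\varepsilon)Np$ is w.o.p. at least $(1+40\varepsilon)\delta$. By (G1) and $\delta\ge\rho N$, w.o.p.,
$$|\mathcal GH|^2\ge\lambda\varepsilon^2|H|^2\qquad\text{for all }H\in\mathcal K_+.$$

Evaluate (8) at an arbitrary matrix $H$. Its first term is nonnegative outside $\mathcal K_+$, and is everywhere at least $-2\sqrt{nr}\,|H|$. So the Gaussian value is w.o.p. at least
$$-\frac{2nr}{\lambda\varepsilon^2}-2n\sqrt r\log n.$$
By (11) and (13), the entry program satisfies

$$\mathbb E|\Phi|\le CnrL^{2-A}. \tag{20}$$

In that program, set
$$Y=Z+\varepsilon E+x/\sqrt n,\qquad W=P_{T^\perp}Z,\qquad R=P_TZ-E+x/\sqrt n.$$
By (9), $Y=-(D-I)x/\sqrt n$, which is supported on $\Omega_0$. Since $\|Z\|<1$, we have $\|W\|\le1$ and
$$|P_TZ-E|^2\le|ZV-U|^2+|Z^TU-V|^2\le4(r-\langle Z,E\rangle).$$
Thus (10) gives $n|R|^2\le8|\Phi|$. By (20) and permutation symmetry, every row and column of $R$ has expected squared norm at most $C\rho L^{2-A}$.

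It remains to show concentration. Differentiating the definition of $R$ and using (9) gives
$$\sqrt n\dot R=\sqrt n\,\dot P_TZ-P_T(\varepsilon\dot\theta+D\dot x+\dot Dx)-\dot\theta+\dot x.$$
Here $|\dot P_TZ|\le|\dot P_U|+|\dot P_V|\le4/\sqrt n$. Lemmas 3 and 4 bound the remaining terms, so $\sqrt n|\dot R|\prec1$.

By (C1), w.o.p. all row and column norms of $R$ are within $L^C/\sqrt n=L^C\sqrt{\rho/r}$ of their means. This proves the proposition. ∎

## 6. From approximate to exact recovery

Let $\Omega_1,\Omega_2,\Omega_3$ be independent Bernoulli sets, also independent of $U,V,\xi$. Give each of them density
$$p_1=\varepsilon\delta/N\ge\varepsilon\rho.$$
Put $\Omega'=\Omega_0\cup\Omega_1$. **The constants in Lemmas 9 and 10 do not depend on $A$.**

**Lemma 9.** *W.o.p., $|P_{\Omega'}H|^2\ge L^{-6}\rho|H|^2$ for all $H\in T$.*

*Proof.* In this proof, define $D$ using $\lambda=L^5$. Let $\mathcal M$ be the inverse of $P_TDP_T$ on $T$, extended by zero on $T^\perp$. Then $\Pi=D^{1/2}\mathcal MD^{1/2}$ is the orthogonal projection onto $D^{1/2}T$. Its derivative is
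$$\dot\Pi=(I-\Pi)\mathcal S\Pi+\Pi\mathcal S^*(I-\Pi),\qquad \mathcal S=D^{1/2}\mathcal S_0D^{-1/2}+\tfrac12\dot DD^{-1},$$
where $\mathcal S_0H=S_1H+HS_2^T$. The first term of $\mathcal S$ has norm at most $2\sqrt{\|D\|/n}\prec r^{-1/2}$.

Freeze $b_e=1$. By (C2), $\max_{a\ne e}|\Pi_{ea}|\prec r^{-1/2}$. The contribution of $\dot D$ to $\dot\Pi_{ee}$ is
$$-\sum_{a\ne e}(\dot D_a/D_a)\Pi_{ea}^2.$$
By (4), its absolute value is at most $3L\max_{a\ne e}|\Pi_{ea}|$. Hence (C1) gives $\Pi_{ee}=\pi+O_\prec(r^{-1/2})$ in the frozen model. The mean $\pi$ does not depend on $e$.

In the unfrozen model,
$$d=\mathbb E\operatorname{tr}\Pi\ge N(1-\varepsilon)p\,\pi.$$
By (3), this implies $\pi\le1-20\varepsilon$. So, w.o.p., the frozen value of $\mathcal M_{ee}$ is at most $(1-\varepsilon)\rho/\lambda$ for every $e$.

Restoring $b_e$ decreases $D_e$ by at most $\lambda/\rho$. The Sherman–Morrison formula therefore gives, in the unfrozen model,
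$$\max_e\mathcal M_{ee}\le\frac{\rho}{\varepsilon\lambda}\le L^{-3}p_1.$$

Condition on $U,V,\xi$. The operator $\mathcal M^{1/2}(I-P_{\Omega_1}/p_1)\mathcal M^{1/2}$ is a sum of independent centered terms. Since $\|\mathcal M\|\le1$, both parameters in matrix Bernstein are at most $L^{-3}$. Its norm is thus at most $1/2$ w.o.p. For $H\in T$, this yields
$$|H|^2-\frac{|P_{\Omega_1}H|^2}{p_1}\le\tfrac12\langle H,DH\rangle\le\tfrac12|H|^2+\frac\lambda{2\rho}|P_{\Omega_0}H|^2.$$
Rearranging proves the lemma. ∎

**Lemma 10.** *There is a constant $C_1$ with the following property. Let $R$ be a function of $U,V,\xi$ whose rows and columns have norm at most $\eta\sqrt\rho$. Then, w.o.p., every $H$ vanishing on $\Omega'\cup\Omega_2\cup\Omega_3$ satisfies*
$$|\langle R,H\rangle|\le L^{C_1}\eta\,\|P_{T^\perp}H\|_*.$$

*Proof.* By scaling, assume $\eta=1$. Condition on $U,V,\xi,\Omega_1$. W.o.p. the following hold:

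- the conclusion of Lemma 9;
- each row and column contains at most $Cr$ positions of $\Omega'$;
- the entries of $P_U-(r/n_1)I$ and $P_V-(r/n_2)I$ are bounded by $\zeta=L^C\sqrt r/n$.

In particular, $|u_i|,|v_j|\le C\sqrt\rho$. We reduce $R$ in three steps.

*Step 1: remove the largest entries.* Let $R_0$ consist of the entries of $R$ whose absolute value exceeds $\rho$. Its rows and columns have $\ell_1$ norm at most $1$, so $\|R_0\|\le1$. Put
$$R_1=R-P_{T^\perp}R_0=(R-R_0)+P_UR_0+R_0P_V-P_UR_0P_V.$$
By Cauchy–Schwarz, the entries of $R_1$ are bounded by $C\rho$. Its row and column norms are bounded by $C\sqrt\rho$.

*Step 2: make all entries small.* Let $\ell_e=(P_T)_{ee}$ and $\mathcal O=P_T-\operatorname{diag}(\ell_e)$. For $e=(i,j)$,
$$1-\ell_e=(1-|u_i|^2)(1-|v_j|^2)\ge1-d/N-3\zeta\ge\varepsilon.$$
The formula for $P_T$ gives $|\mathcal O_{ea}|\le\zeta$ when $e,a$ share a row or column. Otherwise $|\mathcal O_{ea}|\le\zeta^2$. Define
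$$S_e=\Big(1-\frac{1_{e\in\Omega_2}}{p_1}\Big)\frac{(R_1)_e}{1-\ell_e},\qquad R_2=\mathcal OS.$$

The entries of $S$ are independent, centered, and bounded by $C\varepsilon^{-2}$. Their variances sum to at most $C\varepsilon^{-3}$ in every row and column. Each entry of $R_2$ is therefore a sum of independent centered terms bounded by $C\varepsilon^{-2}\zeta$, with total variance at most
$$C\varepsilon^{-3}(\zeta^2+n\zeta^4)\le L^C\zeta^2.$$
Bernstein's inequality gives, w.o.p.,
$$\|S\|\le L^C,\qquad \max_e|(R_2)_e|\le L^C\sqrt r/n.$$
Since $H$ vanishes on $\Omega_2$,
$$\langle R_1,H\rangle=\sum_e(1-\ell_e)S_eH_e=\langle P_{T^\perp}S+R_2,H\rangle.$$

*Step 3: cancel the tangent component.* Condition also on $\Omega_2$. Define
$$S'_e=\Big(1-\frac{1_{e\in\Omega_3}}{p_1}\Big)(R_2)_e,\qquad \mathcal L=P_{\Omega'}(P_TP_{\Omega'}P_T)^{-1}P_T,$$
where the inverse is taken on $T$. Then $P_T\mathcal L=P_T$, and $\|\mathcal L\|^2\le L^6/\rho$ by Lemma 9.

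The entries of $S'$ are independent and centered, with $|S'_e|\le L^C/\sqrt r$ and $\mathbb E(S'_e)^2\le L^C/n$. Thus $\|S'\|\le L^C$ w.o.p.

To bound $\mathcal LS'=\sum_eS'_e\mathcal L(e)$, first note that $\|\mathcal L(e)\|\le\|\mathcal L\|\sqrt{\ell_e}\le L^C$. For a unit vector $z\in\mathbb R^{n_1}$,
$$\sum_e|z^T\mathcal L(e)|^2=\sum_j|\mathcal L^*(z\mathbf e_j^T)|^2\le\|\mathcal L\|^2\sum_j|P_{\Omega'}(z\mathbf e_j^T)|^2\le CL^6n.$$
The transposed estimate is identical. The matrix variance of $\mathcal LS'$ is therefore at most $L^C$. Matrix Bernstein gives $\|\mathcal LS'\|\le L^C$ w.o.p.

Since $H$ vanishes on $\Omega_3$ and $\Omega'$, we have $\langle R_2,H\rangle=\langle S'-\mathcal LS',H\rangle$. Altogether,
$$\langle R,H\rangle=\big\langle P_{T^\perp}R_0+P_{T^\perp}S+(S'-\mathcal LS'),\,H\big\rangle.$$
The matrix paired with $H$ on the right lies in $T^\perp$ and has operator norm at most $L^C$. ∎

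### Proof of Theorem 1(a)

Fix $A=2C_1+8$. The Bernoulli set $\Omega_0\cup\dots\cup\Omega_3$ has expected size at most $(1+53\varepsilon)\delta$. It has at most $m$ elements w.o.p., so we may couple $\Omega$ to contain it on this event.

Take $Y,W,R$ from Proposition 8, setting $R=0$ on the exceptional event. Apply Lemma 10 with $\eta=L^{2-A/2}$. Then $L^{C_1}\eta=L^{-2}\le\varepsilon/2$.

Let $H\ne0$ vanish on $\Omega$, and put $w=\|P_{T^\perp}H\|_*$. Lemma 9 gives $w>0$. Since $\langle Y,H\rangle=0$,
$$(1+\varepsilon)|\langle E,H\rangle|\le|\langle W,H\rangle|+|\langle R,H\rangle|\le(1+\varepsilon/2)w.$$
Hence $h(H)>0$, and $M$ is the unique solution. ∎

## 7. Small ranks: proof of Theorem 2

By Theorem 1 with $\varepsilon=1/2$, and by (3), we may assume $r\le(2\log n)^{C_0}$. Put
$$\bar r=r+\log n,\qquad \omega=\sqrt{\bar r/n}.$$
By the coupling used above, it suffices to treat a Bernoulli set $\Omega$ of density $p=m/(2N)$. We may assume that $np/\bar r$ exceeds a large constant. Each probabilistic assertion in this section fails with probability $O(n^{-12})$.

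Define the norm
$$\|S\|_\#=\max\Big\{\|S\|,\ \omega^{-1}\max_i|\mathbf e_i^TSV|,\ \omega^{-1}\max_j|U^TS\mathbf e_j|\Big\},$$
and let $\|\cdot\|_\circ$ be its dual norm. Write $\|H\|_1=\sum_e|H_e|$.

We have $\max_i|u_i|,\max_j|v_j|\le C\omega$. Consequently $\|E\|_\#\le C$.

**Lemma 11.** *For every fixed $\eta>0$ there is $K$ such that, with probability $1-O(n^{-12})$, all matrices $S,H$ satisfy*
$$|\langle P_TS,H\rangle|\le\|S\|_\#\Big(2K\frac{\sqrt{\bar r}}n\|H\|_1+\eta\|H\|_\circ\Big).$$

*Proof.* Constants denoted by $C$ do not depend on $K$. Put $t=K\sqrt{\bar r}/n$ and $\chi(y)=\operatorname{sign}(y)(|y|-t)_+$. We apply $\chi$ entrywise to vectors and matrices.

We claim that, simultaneously for all $F\in\mathbb R^{n_1\times r}$ with $\|F\|\le1$ and row norms at most $C\omega$,

$$\|\chi(FV^T)\|_\#\le C\sqrt{\log K}/K. \tag{21}$$

Write $V=\Gamma(\Gamma^T\Gamma)^{-1/2}$, where the rows of $\Gamma$ are independent copies of $g\sim\mathcal N(0,I_r/n_2)$. Standard Gaussian singular value bounds give $\|V-\Gamma\|\le C\omega$.

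The submatrix formed by any specified $l$ rows of $\Gamma$ has norm at most $(\sqrt l+\sqrt r+y)/\sqrt{n_2}$, except with probability $\exp(-y^2/2)$. A union bound shows that every submatrix of $V$ with at most $Cn/K^2$ rows has norm at most $C\sqrt{\log K}/K$. The same holds for $U$.

Every row and column of $FV^T$ has norm at most $C\omega$. Every row and column of $\chi(FV^T)$ therefore has norm at most $C\omega$ and at most $Cn/K^2$ nonzero entries. This proves (21) for the last two terms in the definition of $\|\cdot\|_\#$.

For the operator norm, we first show that, uniformly over $|a|,|a'|\le C\omega$,

$$\big|\langle\chi(Va),\chi(Va')\rangle-n_2\,\mathbb E\,\chi(\langle a,g\rangle)\chi(\langle a',g\rangle)\big|\le C\omega^2n^{-1/3}. \tag{22}$$

With $\Gamma$ in place of $V$, the inner product is a sum of $n_2$ independent variables of subexponential norm at most $C\omega^2/n$. For fixed $a,a'$, Bernstein's inequality gives (22) with failure probability $2\exp(-cn^{1/3})$. Take a union bound over a net of mesh $n^{-2}$ and size $\exp(Cr\log n)$. The Lipschitz property of $\chi$ extends the estimate to all pairs. Replacing $\Gamma$ by $V$ costs at most $C\omega^3$, which proves (22).

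Let $a_i$ be the rows of $F$, and let $z$ be a unit vector. Set
$$\phi(g)=\sum_iz_i\chi(\langle a_i,g\rangle).$$
By (22),
$$|z^T\chi(FV^T)|^2\le n_2\mathbb E\phi^2+C\bar rn^{-1/3}.$$
The function $\phi$ is odd. The Gaussian Poincaré inequality and $\|F\|\le1$ give
$$n_2\mathbb E\phi^2\le\mathbb E|\nabla\phi|^2\le\sum_iz_i^2\,\mathbb P(|\langle a_i,g\rangle|>t)\le C/K^2.$$
Since $\bar rn^{-1/3}\to0$, this proves (21). The transposed statement holds for $U$.

Finally, suppose $\|S\|_\#\le1$, and decompose $P_TS$ by (1). Both $F_1$ and $F_2$ have operator norm at most $1$ and row norms at most $C\omega$. Thus $P_TS$ is the sum of a matrix with entries bounded by $2t$ and the matrix $\chi(F_1V^T)+\chi(UF_2^T)$. The latter has $\#$-norm at most $\eta$ when $K$ is large enough. ∎

**Lemma 12.** *With probability $1-O(n^{-12})$, every $H$ vanishing on $\Omega$ satisfies*
$$p\|H\|_1\le C\sqrt{np}\,\|H\|_\circ.$$

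*Proof.* It suffices to bound
$$\Xi=\sup_{\|H\|_\circ\le1}\sum_e(p-1_{e\in\Omega})|H_e|.$$
Let $W$ have independent random signs on $\Omega$ and zeros elsewhere. Symmetrization and the Rademacher contraction principle [LT] give
$$\mathbb E[\Xi\mid U,V]\le2\,\mathbb E_W\|W\|_\#.$$

For fixed $W$, concentration on the sphere shows that the $L^{\log n}$ norm of $\|W\|_\#$, over $U,V$, is at most $C\|W\|$.

Seginer's theorem [Se] bounds the expected norm of a matrix with i.i.d. centered entries by a constant times its expected largest row or column norm. Since $np\ge\log n$, it gives $\mathbb E\|W\|\le C\sqrt{np}$. Minkowski's and Markov's inequalities now yield $\mathbb E[\Xi\mid U,V]\le C\sqrt{np}$ with the required probability.

Condition on $U,V$. Since $\|S\|_\#\le|S|/\omega$, we have $|H|\le\|H\|_\circ/\omega$. Let $\Xi_e$ be the value of $\Xi$ after resampling the indicator of $e$, and let $\mathbb E'$ average over the resampling. Testing with a maximizer $H$ for $\Xi$ gives
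$$\sum_e\mathbb E'(\Xi-\Xi_e)_+^2\le p|H|^2\le p/\omega^2.$$

The exponential Efron–Stein inequality [BLM, Corollary 3] states that an almost sure bound $v$ on this sum implies $\mathbb P(\Xi>\mathbb E\Xi+y)\le\exp(-y^2/(4v))$. Taking $y=7\sqrt{np}$ gives probability at most $n^{-12}$. ∎

To finish the proof of Theorem 2, fix a small $\eta\le1/4$ and take $K$ from Lemma 11. Then take $np/\bar r$ sufficiently large. Lemmas 11 and 12 show that, for all $S$ and all $H$ vanishing on $\Omega$,
$$|\langle P_TS,H\rangle|\le2\eta\|S\|_\#\|H\|_\circ.$$

Let such an $H$ be nonzero, and put $w=\|P_{T^\perp}H\|_*$. Since $|\langle P_{T^\perp}S,H\rangle|\le\|S\|_\#\,w$, we get
$$\|H\|_\circ\le w+2\eta\|H\|_\circ.$$
Hence $0<\|H\|_\circ\le2w$. Taking $S=E$ gives $|\langle E,H\rangle|\le C\eta w<w$ when $\eta$ is small enough. Thus $h(H)>0$, and $M$ is the unique solution of (P). ∎
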